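\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\eps}{\varepsilon}

\title[Local limits on acylindrically hyperbolic groups]{Local limit theorems for random walks on acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
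We show that for every finitely supported admissible random walk on an acylindrically hyperbolic group, symmetric or not, the sequence $n^{3/2}R^np_n$ has a finite limit along multiples of the period. Here $p_n$ is the return probability and $1/R$ is the spectral radius. In particular, the conjectured bound $p_n=O(R^{-n}n^{-3/2})$ holds on these groups.
We then show that the limit is positive whenever self-avoiding polygons satisfy an entropy gap. This gives the asymptotic $p_n\sim CR^{-n}n^{-3/2}$ for open families of walks on every finitely generated acylindrically hyperbolic group, including mapping class groups, and for simple random walk on right-angled Artin groups with sparse defining graphs.
The main step is an exact encoding of closed paths by Galton--Watson trees, which takes the place of Ancona inequalities.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be a finitely supported probability measure on a group $\Gamma$. We assume that $\mu$ is \emph{admissible}, i.e.\ its support generates $\Gamma$ as a semigroup. We write $p_n(x)=\mu^{*n}(x)$ and $p_n=p_n(e)$, and let $R$ be the radius of convergence of $G(r)=\sum p_nr^n$. The local limit problem asks for the subexponential factor in the decay of $p_n$. For aperiodic walks in negative curvature, the answer is often $n^{-3/2}$.

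\begin{enumerate}[(i)]
\item On non-abelian free groups, $p_n\sim CR^{-n}n^{-3/2}$ (Gerl and Woess \cite{GW}, Lalley \cite{Lal}).
\item The same holds for symmetric walks on cocompact Fuchsian groups (Gou\"ezel and Lalley \cite{GL}), and on all non-elementary hyperbolic groups (Gou\"ezel \cite{Gou}).
\item It holds for symmetric walks on non-elementary relatively hyperbolic groups, provided they are spectrally non-degenerate (Dussaule \cite{Dus}).
\item It can fail on free products. Cartwright \cite{Car} found the factor $n^{-d/2}$ on $\ZZ^d*\ZZ^d$ for $d\geq5$, and Dussaule, Peign\'e and Tapie \cite{DPT} found the factors $n^{-5/3}$ and $n^{-3/2}(\log n)^{-1/2}$.
\item A folklore conjecture says that $p_n=O(R^{-n}n^{-3/2})$ for simple random walk on every transient transitive graph. Tang \cite{Tang} proved this for graphs with a closed, transitive, amenable, non-unimodular group of automorphisms.
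\end{enumerate}

The groups in (i)--(iv) are all acylindrically hyperbolic \cite{Osin}. So are the mapping class groups of closed orientable surfaces of positive genus, the groups $\mathrm{Out}(F_k)$ for $k\geq2$, and the non-cyclic directly indecomposable right-angled Artin groups. However, the proofs of (ii) and (iii) rely on Ancona inequalities at the spectral radius and on a symbolic coding of geodesics. To our knowledge, no local limit theorem has been proved for the larger class.

Our main result applies to the whole class, and needs neither symmetry nor a non-degeneracy hypothesis. Let $\tau=\gcd\{n\geq1\mid p_n>0\}$ be the period. For each $x$, the integers $n$ with $p_n(x)>0$ lie in one residue class modulo $\tau$, and limits involving $p_n(x)$ are always taken along that class.

\begin{theorem}[Local limit theorem]\label{thm:limit}
Let $\Gamma$ be acylindrically hyperbolic, and let $\mu$ be finitely supported and admissible. Then for every $x\in\Gamma$, the following limit exists and is finite.
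\begin{align*}
C_\mu(x)=\lim_{n\to\infty}n^{3/2}R^np_n(x)
\end{align*}
The function $C_\mu$ is either everywhere positive or identically zero.
\end{theorem}

This proves the conjecture in (v) for all locally finite Cayley graphs of acylindrically hyperbolic groups. The examples in (iv) show that the alternative $C_\mu=0$ cannot be removed.

We next give a criterion that rules out this alternative. A \emph{polygon} is a closed path that has no repeated vertex other than its endpoints. Let $\pi_l$ be the probability that the first $l$ steps of the walk form a polygon. The number $G(R)$ is finite (see Lemma \ref{lem:green}).

\begin{theorem}[Polygon gap implies positivity]\label{thm:gap}
In the setting of Theorem \ref{thm:limit}, suppose that the following inequality holds.
\begin{align}\label{eq:gap}
\limsup_{l\to\infty}\pi_l^{1/l}<\frac{1}{R\,G(R)}
\end{align}
Then $C_\mu>0$, and so $p_n(x)\sim C_\mu(x)R^{-n}n^{-3/2}$ for all $x$.
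\end{theorem}

We verify \eqref{eq:gap} in two situations. In the first one, the group is arbitrary.

\begin{theorem}[Open families of walks]\label{thm:open}
Every finitely generated acylindrically hyperbolic group $\Gamma$ contains a free pair $a_1,a_2$ with the following property. For every finite set $S\subset\Gamma$ containing $a_1^{\pm1},a_2^{\pm1}$, there is an $\eps>0$ such that $C_\mu>0$ for every admissible $\mu$ supported in $S$ that gives each of these four elements mass at least $\frac14-\eps$.
\end{theorem}

In the second one, the measure is the standard one.

\begin{theorem}[Right-angled Artin groups]\label{thm:raag}
Let $k\geq1$, and let $\Gamma$ be the right-angled Artin group of a finite graph with maximal degree at most $k$ and with at least $10(k+1)^4$ vertices. Then simple random walk on the standard generators satisfies $p_{2n}\sim CR^{-2n}n^{-3/2}$ for some $C>0$.
\end{theorem}

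When the graph is connected, for instance a long path or cycle, these groups are not relatively hyperbolic.

\begin{remark}
Our results do not decide which alternative of Theorem \ref{thm:limit} holds for every given walk. For example, we do not know whether $C_\mu>0$ for simple random walk on the Humphries generators of a mapping class group.
\end{remark}

\subsection*{Why we care about existence of the limit}

\subsubsection*{Lower bounds become asymptotics}
By Theorem \ref{thm:limit}, an estimate $p_n\geq cR^{-n}n^{-3/2}$ along any subsequence already implies an exact asymptotic. So does an estimate $G'(r)\geq c(R-r)^{-1/2}$ along any sequence $r\nearrow R$. In \cite{GL} and \cite{Gou}, the passage from $G'$ to $p_n$ uses self-adjointness of the Markov operator, which we do not need.

\subsubsection*{The other exponents}
The proof associates a Galton--Watson tree to the walk, and shows that $C_\mu>0$ exactly when this tree is critical with finite variance. Every other behaviour, including those in (iv), therefore comes from a tree that is subcritical or has infinite variance. These are the familiar regimes of simply generated trees \cite{Jan}.

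\subsection*{Ideas behind the proofs}

\subsubsection*{Cutting loops into branches}
We use an action on a quasi-tree to construct a cone $K\subset\Gamma$ whose outward pointing translates are nested exactly, and not just coarsely. A branch of a path is a subloop that enters such a translate through a prescribed word, stays inside, and leaves through another prescribed word. The interior of a branch can be replaced by any other loop in the cone. Consequently, loops in $K$ are parameterized by labelled plane trees.

\subsubsection*{Comparing cone loops with all loops}
Acylindricity and non-amenability show that a loop can be moved into $K$ from at least half of its vertices. This lets us transfer estimates from loops in $K$ to arbitrary loops.

\subsubsection*{The polygon gap}
Every loop of length $n$ is a polygon with subloops of length at most $n/2$ attached. If \eqref{eq:gap} holds and $C_\mu=0$, an induction on $n$ shows that $R^np_n$ decays exponentially, which contradicts the definition of $R$. The role of \eqref{eq:gap} is similar to that of the entropy gap in Yang's statistically convex-cocompact actions \cite{Yang}.

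\section{Preliminaries}

\subsection{Green Functions}

Let $G(x|r)=\sum p_n(x)r^n$. For fixed $x$, pick $k$ with $p_k(x^{-1})>0$. We then have the following comparison.
\begin{align}\label{eq:harnack}
p_n(x)\leq \frac{p_{n+k}}{p_k(x^{-1})}
\end{align}

Finiteness of $G(R)$ on non-amenable groups is due to Guivarc'h (see \cite{Woess}). We need a quantitative version.

\begin{lemma}\label{lem:green}
Suppose $a_1,\ldots,a_N$ freely generate a free subsemigroup of $\Gamma$, where $N\geq2$. Then $G(R)<\infty$. If $\mu(a_i^{\pm1})\geq\beta>0$ for all $i$, then the following bound holds.
\begin{align*}
R\,G(R)\leq\frac{\sqrt N}{\beta(N-1)}
\end{align*}
\end{lemma}

\begin{proof}
Fix $r\in[R/2,R)$, and give a step $s$ the weight $r\mu(s)$. The ratio $F(x)=G(x|r)/G(r)$ is the total weight of the paths from $e$ stopped at their first visit to $x$, so $F(xy)\geq F(x)F(y)$. The function $\phi(x)=F(x)F(x^{-1})$ is thus supermultiplicative. It is also summable, since $\sum_xG(x|r)G(x^{-1}|r)=\sum(n+1)p_nr^n$. Summing over the free semigroup gives $\sum_i\phi(a_i)<1$, so $\phi(a)\leq1/N$ for some $a=a_i$.

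Let $Q$ be the $2\times2$ matrix of weights of non-trivial paths between points of $\{e,a\}$ with no intermediate visit to this set. Then
\begin{align*}
(I-Q)^{-1}=G(r)\begin{pmatrix}1&F(a)\\F(a^{-1})&1\end{pmatrix}.
\end{align*}
Inverting this matrix gives
\begin{align*}
G(r)\sqrt{Q_{12}Q_{21}}=\frac{\sqrt{\phi(a)}}{1-\phi(a)}\leq\frac{\sqrt N}{N-1}.
\end{align*}
The entries $Q_{12}$ and $Q_{21}$ are bounded below by the weights of shortest paths, and are at least $r\beta$ under the extra hypothesis. Letting $r\nearrow R$ proves both claims.
\end{proof}

Acylindrically hyperbolic groups contain non-abelian free subgroups, so the lemma applies to them. Let $f_n$ be the probability that the first return to $e$ occurs at time $n$, and let $U(r)=\sum f_nr^n$. Since $G=1/(1-U)$, we get $U(R)<1$.

\subsection{Actions on Quasi-Trees}

An isometric action is \emph{acylindrical} if for every $\eps$ there are $L_0$ and $M$ such that, given two points at distance at least $L_0$, at most $M$ group elements move both points by at most $\eps$. A \emph{quasi-tree} is a connected graph quasi-isometric to a tree. We use the following theorem, which builds on the work of Bestvina, Bromberg and Fujiwara \cite{BBF}.

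\begin{theorem}[Balasubramanya \cite{Bal}]
Every acylindrically hyperbolic group has a non-elementary acylindrical action on a quasi-tree.
\end{theorem}

Fix such an action on $(T,d)$, and a vertex $o\in T$. By \cite[Theorem 1.1]{Osin}, there is a loxodromic element $g_0$, and an element $h$ that does not fix the attracting point of $g_0$. Let $S$ be the support of $\mu$, and fix words $w_0$ and $\bar w_0$ in $S$ that represent $g_0$ and $g_0^{-1}$.

We write $(\xi|\eta)_q$ for the Gromov product, and recall that $(\xi|\eta)_q+(\xi|q)_\eta=d(\eta,q)$. We also use the following variant.
\begin{align*}
\langle\xi,\eta\rangle_q=\sup\{d(q,\gamma)\mid\gamma\text{ is a path in $T$ from $\xi$ to $\eta$}\}
\end{align*}
Its advantage is that for every $t$, the relation $\langle\xi,\eta\rangle_q>t$ is \emph{transitive}, because paths can be concatenated.

Quasi-trees are hyperbolic, and every path from $\xi$ to $\eta$ passes uniformly close to every point of a geodesic $[\xi,\eta]$ (the bottleneck property, see \cite{Man}). We can therefore pick $\Delta\geq1$ such that the following hold.
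\begin{enumerate}[(T1)]
\item $(\xi|\zeta)_q\geq\min\{(\xi|\eta)_q,(\eta|\zeta)_q\}-\Delta$.
\item $(\xi|\eta)_q\leq d(q,[\xi,\eta])\leq\langle\xi,\eta\rangle_q\leq(\xi|\eta)_q+\Delta$.
\item $(g_0^io|g_0^ko)_{g_0^jo}\leq\Delta$ whenever $i\leq j\leq k$.
\item Every element of $S$, and every prefix of $w_0$ or $\bar w_0$, moves $o$ by at most $\Delta$.
\end{enumerate}
Let $L_0$ and $M$ be the acylindricity constants for $\eps=30\Delta$.

\subsection*{List of notation}
\begin{itemize}
\item[-] $S$-path: A sequence in $\Gamma$ whose increments $x_i^{-1}x_{i+1}$ lie in $S$.
\item[-] $K$: The cone (Definition \ref{def:cone}).
\item[-] $u$, $\bar u$: The words that open and close a branch.
\item[-] $h_n$, $H(r)$: The weight of the cone loops of length $n$, and its generating function.
\item[-] $|\sigma|$, $b(\sigma)$: The length and the number of branches of a skeleton $\sigma$.
\item[-] $c$, $C$: Positive constants that may change from line to line.
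\end{itemize}

\section{Cones in Acylindrically Hyperbolic Groups}

\subsection{Construction of the Cone}

Fix finitely many closed $S$-paths based at $e$ whose lengths have greatest common divisor $\tau$, and let $\rho$ bound $d(o,xo)$ over their vertices $x$. Pick $N$ such that
\begin{align*}
d(o,g_0^jo)>\max\{L_0,\,20\Delta,\,\rho+2\Delta\}\qquad\text{for all }j\geq N.
\end{align*}
Set $g=g_0^N$, $o_j=g^jo$, and $L=d(o_0,o_1)$.

\begin{definition}[Cone and outward elements]\label{def:cone}
The \emph{cone} is the set
\begin{align*}
K=\{x\in\Gamma\mid\langle xo,o_{-2}\rangle_{o_{-1}}\leq2\Delta\}.
\end{align*}
An element $z\in\Gamma$ is \emph{outward} if $\langle o_{-2},zo_{-2}\rangle_{zo_{-1}}>10\Delta$.
\end{definition}

We record three immediate properties.
\begin{enumerate}[(K1)]
\item We have $g^{-2}\notin K$, since $L>2\Delta$.
\item If $j\geq0$ and $d(xo,g_0^jo)<d(o_{-1},g_0^jo)-2\Delta$, then $x\in K$. Indeed, $g_0^j\in K$ by (T2) and (T3), and $\langle xo,g_0^jo\rangle_{o_{-1}}>2\Delta$, so transitivity applies. In particular, the closed paths fixed above lie in $K$.
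\item The elements $e$ and $g^2$ are outward. For $g^2$, this follows from $(o_{-2}|o_0)_{o_1}\geq L-\Delta$.
\end{enumerate}

\begin{lemma}[Nesting]\label{lem:nest}
Suppose $z_0$ and $z$ are outward, and both $z$ and $zg^{-2}$ lie in $z_0K$. Then $zK\subset z_0K$.
\end{lemma}

\begin{proof}
Set $p=o_{-2}$, $q_0=z_0o_{-1}$, $q=zo_{-1}$, $D_0=d(p,q_0)$, and $D=d(p,q)$. Since $z_0$ is outward, transitivity shows that $x\in z_0K$ if and only if $\langle xo,p\rangle_{q_0}\leq2\Delta$. In that case $(xo|q_0)_p\geq D_0-2\Delta$. Similarly, $x\in zK$ implies $(xo|q)_p\geq D-2\Delta$.

We apply (T1) twice along the chain $zo_{-2},q_0,zo,q$, and then use that $z$ is outward.
\begin{align*}
\min\{D_0,D\}-4\Delta\leq(zo_{-2}|q)_p=D-(zo_{-2}|p)_q<D-9\Delta
\end{align*}
Hence $D_0<D-5\Delta$. Now let $x\in zK$. Then $(xo|zo)_p\geq D-3\Delta$, so the geodesic $[xo,zo]$ stays at distance at least $D-3\Delta-D_0>2\Delta$ from $q_0$. Since $z\in z_0K$, transitivity gives $x\in z_0K$.
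\end{proof}

\begin{lemma}[Turning outward]\label{lem:turn}
There are $v_1,v_2\in\Gamma$ such that for every $x\in\Gamma$, one of $xv_1$ and $xv_2$ is outward.
\end{lemma}

\begin{proof}
The products $(o_j|ho_j)_o$ are bounded for $j\geq0$, by the choice of $h$. Let $\xi=x^{-1}o_{-2}$ and $k\geq2$. By (T1), there is a $t\in\{e,h\}$ for which $(\xi|to_{k-1})_{to}$ is at most a constant independent of $x$ and $k$. For a large enough $k$, which does not depend on $x$, we thus have $(\xi|to)_{to_{k-1}}\geq L$. By (T3), we also have $(to|to_{k-2})_{to_{k-1}}\geq L-\Delta$. Therefore $(\xi|to_{k-2})_{to_{k-1}}\geq L-2\Delta>10\Delta$, which implies that $xtg^k$ is outward. We take $v_1=g^k$ and $v_2=hg^k$.
\end{proof}

\subsection{Exposed Vertices}

The next lemma is a relative of the supporting hyperplane theorems used in percolation by Hutchcroft \cite{Hut}, and by Choi and Seo \cite{CS}.

\begin{lemma}[Half of the vertices are exposed]\label{lem:exposed}
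There is a finite set $V\subset K$ with the following properties.
\begin{enumerate}[(i)]
\item For each $v\in V$, there are $S$-paths in $K$ from $e$ to $v$ and from $v$ to $e$.
\item Let $A$ be the vertex set of a finite $S$-path, and call $x\in A$ \emph{exposed} if $vx^{-1}A\subset K$ for some $v\in V$. Then at least half of the elements of $A$ are exposed.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\Gamma$ is non-amenable, there is a finite set $V_0$ such that $|BV_0^{-1}|\geq4M|B|$ for all finite $B\subset\Gamma$. Let $V=g^kV_0$ for a large $k$. To reach $g^kv_0$, we follow $w_0^{Nk}$ and then a fixed word for $v_0$. To return, we follow a fixed word for $v_0^{-1}$ and then $\bar w_0^{Nk}$. For large $k$ these paths lie in $K$, by (K2), which proves (i). By (T1) and (T3), we may also assume that $(o_{-1}|vo)_{o_1}\leq2\Delta$ for all $v\in V$.

Let $B$ be the set of elements of $A$ that are not exposed, and let $z=xv^{-1}$ with $x\in B$ and $v\in V$. We first show that both $zo_{-1}$ and $zo_1$ lie within $4\Delta$ of $Ao$. Joining consecutive points of $Ao$ by geodesics gives a connected set $\widehat A$ in the $\Delta$-neighbourhood of $Ao$. The set $A$ contains $x\in zK$ as well as a point outside $zK$. By transitivity, $\widehat A$ comes within $2\Delta$ of $zo_{-1}$. We can then go from $zo_{-1}$ to $xo=zvo$ by a segment of length at most $2\Delta$ followed by a path in $\widehat A$. By (T2), this route comes within $3\Delta$ of $zo_1$, and it cannot do so along the initial segment. This proves the assertion.

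By (T1) and (T3), there is a sign $i\in\{-1,1\}$ with $(o|zo_i)_{zo}\leq2\Delta$. We assign to $z$ a pair $(i,a)$, where $a\in A$ and $d(ao,zo_i)\leq4\Delta$. Then $(o|ao)_{zo}\leq6\Delta$, which gives
\begin{align*}
(zo|o)_{ao}\geq L-10\Delta,\qquad d(zo,ao)\leq L+4\Delta.
\end{align*}
If $z$ and $z'$ are assigned the same pair, then $d(zo_i,z'o_i)\leq8\Delta$, and (T1) gives
\begin{align*}
d(zo,z'o)\leq2(L+4\Delta)-2(L-11\Delta)=30\Delta.
\end{align*}
By acylindricity, each pair is assigned at most $M$ times. Hence $4M|B|\leq|BV^{-1}|\leq2M|A|$, which proves (ii).
\end{proof}

\section{The Branching Structure of Loops}

\subsection{Construction of Skeletons}

Let $\ell$ be the length of the word $w_0^{2N}\bar w_0^{2N}$. To keep occurrences of this word from overlapping, we colour the steps of the walk at random. That is, from now on words are written in the alphabet $S\times\{0,1,\ldots,\ell\}$, and the letter $(s,j)$ represents $s$, has colour $j$, and has weight $\mu(s)/(\ell+1)$. The weight $\wt(w)$ of a word is the product of the weights of its letters. The words of length $n$ representing $x$ still have total weight $p_n(x)$.

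Let $u$ and $\bar u$ be the words $w_0^{2N}$ and $\bar w_0^{2N}$, coloured so that the $j$-th letter of $u\bar u$ has colour $j$. They represent $g^2$ and $g^{-2}$. A \emph{gate} in a word is an occurrence of $u$ or $\bar u$. Because of the colours, distinct gates have no letter in common.

The \emph{vertices} of a word are the elements represented by its prefixes. A \emph{loop} is a word that represents $e$, and a \emph{cone loop} is a loop with all its vertices in $K$. The empty word is a cone loop. Let $h_n$ be the total weight of the cone loops of length $n$, and let $H(r)=\sum h_nr^n$. We set $Y=H(R)$, so that $1\leq Y\leq G(R)<\infty$.

\begin{definition}[Branches and skeletons]
Suppose $w=\alpha\,u\,\omega\,\bar u\,\beta$, where $\alpha u$ represents an outward element $z$, and $\omega$ is a cone loop. We call this occurrence of $u\omega\bar u$ a \emph{branch} of $w$, with \emph{base} $z$ and \emph{interior} $\omega$. A \emph{skeleton} is a word $\sigma$ whose branches all have empty interior, and $b(\sigma)$ denotes its number of branches.
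\end{definition}

The vertices of $w$ along the interior of a branch lie in $zK$. The branch itself starts and ends at $zg^{-2}$, which is outside $zK$ by (K1).

\begin{lemma}[Branches do not cross]\label{lem:cross}
Two distinct branches of a word either have no letter in common, or one lies in the interior of the other. If a branch with base $z$ lies in the interior of a branch with base $z_0$, then $zK\subset z_0K$.
\end{lemma}

\begin{proof}
Two distinct branches cannot have the same opening gate. If they did, the earlier closing gate would lie in the interior of the longer branch and end at $zg^{-2}\notin zK$.

Suppose then that a branch with base $z_0$ opens before a branch with base $z$, and that they share a letter. The opening gate of the second lies in the interior of the first, so $z,zg^{-2}\in z_0K$. Lemma \ref{lem:nest} gives $zK\subset z_0K$. Hence the interior of the second branch and its last vertex are contained in $z_0K$. The closing gate of the first branch ends outside $z_0K$. It therefore neither lies in the interior of the second branch nor closes it, and must come after it.
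\end{proof}

\begin{proposition}[Skeleton decomposition]\label{prop:skeleton}
Every word is obtained in exactly one way from a skeleton $\sigma$ by inserting a cone loop as the interior of each of its $b(\sigma)$ branches. The resulting word represents the same element as $\sigma$, and it is a cone loop if and only if $\sigma$ is.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cross}, the maximal branches of a word are disjoint. Replace the interior of one of them, with base $z$, by another cone loop. The vertices outside that interior do not move, so the modified branch is still a branch, and the branches disjoint from it are unaffected.

We claim that the modified branch is still maximal. Otherwise it lies in the interior of a branch with base $z_0$, and $zK\subset z_0K$. Undoing the replacement only changes vertices within $zK$, so it leaves the larger branch a branch. This contradicts maximality in the original word.

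Replacements thus preserve the collection of maximal branches. Emptying all maximal branches is therefore inverse to filling the branches of a skeleton. Finally, if the word is a cone loop, then $z,zg^{-2}\in K$. Since $e$ is outward, Lemma \ref{lem:nest} gives $zK\subset K$, and the word remains a cone loop after any replacement.
\end{proof}

We define the \emph{mass} of a skeleton as follows.
\begin{align*}
\mass(\sigma)=\wt(\sigma)R^{|\sigma|}Y^{b(\sigma)}
\end{align*}
By Proposition \ref{prop:skeleton}, the skeletons representing $x$ have total mass $G(x|R)$, which is finite by \eqref{eq:harnack}. The skeletons that are cone loops have total mass $Y$.

\subsection{Two Counting Estimates}

We first show that cone loops account for a definite share of first returns.

\begin{lemma}\label{lem:compare}
There are constants $C$ and $J$ such that $f_n\leq C\sum_{j=0}^Jh_{n+j}$ for all $n\geq1$.
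\end{lemma}

\begin{proof}
Consider a loop with vertices $x_0,\ldots,x_{n-1}$. By Lemma \ref{lem:exposed}, the number of indices $i$ for which $x_i$ is exposed is at least half the number of indices $i$ for which $x_i$ appears only once in this list. We sum this inequality over all loops of length $n$. Weights are invariant under cyclic rotation, so the loops in which $e$ is exposed have total weight at least $f_n/2$.

For such a loop $\omega$, some $v\in V$ translates all its vertices into $K$. A fixed path in $K$ from $e$ to $v$, followed by $\omega$, followed by a fixed path in $K$ back to $e$, is a cone loop. For each $v$, this operation is injective, and changes the length by a constant and the weight by a constant factor.
\end{proof}

We next show that long skeletons have many branches. The argument is in the style of Kesten's pattern theorem \cite{Kes}.

\begin{lemma}[Skeletons with few branches are rare]\label{lem:pattern}
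There are $\eps,c>0$ such that for every $x$ and $m$, the skeletons $\sigma$ representing $x$ with $|\sigma|=m$ and $b(\sigma)\leq\eps m$ have total mass at most $2G(x|R)e^{-cm}$.
\end{lemma}

\begin{proof}
Let $v_1,v_2$ be as in Lemma \ref{lem:turn}. For $i=1,2$, fix words $\alpha_i$ and $\beta_i$ of colour $0$ that represent $v_ig^{-2}$ and its inverse, and call the loop $\alpha_iu\bar u\beta_i$ a \emph{bud}. At every vertex $y$, we select a bud for which $yv_i$ is outward. Inserting it at $y$ creates a branch with empty interior. Let $\kappa>0$ be the minimum of $\wt(w)R^{|w|}Y$ over the two buds $w$, and set $\eps=\min\{1/(2\ell),\kappa/32\}$ and $j=\lfloor\eps m\rfloor$.

Let $\sigma$ be a skeleton as in the statement. At least $m/2$ of its $m+1$ vertex positions do not lie strictly between the two ends of a branch. Choose $j$ of these positions and insert the selected buds there, to get a word $\sigma'$.

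We claim that $\sigma'$ is a skeleton with $b(\sigma)+j$ branches. The old branches survive, and each bud supplies a new one. By Lemma \ref{lem:cross}, a gate belongs to at most one branch as its opening or closing gate. Any further branch would thus be bounded by gates of $\sigma$. Deleting the buds from its interior would give a branch of $\sigma$, but no bud was inserted in such a branch. This proves the claim, and shows that $\mass(\sigma')\geq\kappa^j\mass(\sigma)$.

We can recover $\sigma$ and the chosen positions from $\sigma'$ once we know which of its at most $2j$ branches are new, and which bud each came from. This leaves at most $8^j$ possibilities. If $Z_m$ denotes the mass to be estimated, we get
\begin{align*}
Z_m\binom{\lceil m/2\rceil}{j}\kappa^j\leq8^jG(x|R).
\end{align*}
The binomial coefficient is at least $(2\eps)^{-j}$, so $Z_m\leq2^{-j}G(x|R)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

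Pick a random skeleton $\sigma$ among the cone loops, with probability $\mass(\sigma)/Y$, and set $m=|\sigma|/\tau$ and $b=b(\sigma)$. Consider the Galton--Watson tree in which each individual carries an independent copy of $\sigma$, and has $b$ children. Let $W_j$ be the sum of the values of $m$ over all individuals in $j$ independent such trees, with $W_0=0$.

Applying Proposition \ref{prop:skeleton} recursively identifies cone loops $\omega$ with finite labelled plane trees. In a finite tree, the numbers $b-1$ add up to $-1$, so the tree corresponding to $\omega$ has probability $\wt(\omega)R^{|\omega|}/Y$. These probabilities add up to $1$. Hence the tree is almost surely finite, $\EE b\leq1$, and
\begin{align}\label{eq:tree}
\PP(W_1=n)=\frac{R^{\tau n}h_{\tau n}}{Y}.
\end{align}

We check the remaining hypotheses of Proposition \ref{prop:gw} in the appendix. The empty word gives $(m,b)=(0,0)$. The closed paths fixed before Definition \ref{def:cone}, taken with colour $0$, give values $(m,0)$ whose first coordinates have greatest common divisor $1$. The word $u\bar u$ is a cone loop with one branch, by (K2) and (K3). The support of $(m,b)$ therefore generates $\ZZ^2$. The tail hypothesis is Lemma \ref{lem:pattern} for $x=e$.

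\begin{proof}[Proof of Theorem \ref{thm:limit}]
A loop of length $n$ consisting of $j$ excursions from $e$ has an excursion of length at least $n/j$. This gives the following bound.
\begin{align}\label{eq:excursions}
n^{3/2}R^np_n\leq\sum_{j\geq1}j^{5/2}\,U(R)^{j-1}\sup_{i\geq n/j}\left(i^{3/2}R^if_i\right)
\end{align}
Recall that $U(R)<1$. We now consider the two cases of Proposition \ref{prop:gw}.

\emph{Case 1: $\EE b<1$ or $\Var b=\infty$.} Then $R^nh_n=o(n^{-3/2})$ by \eqref{eq:tree}, and $R^nf_n=o(n^{-3/2})$ by Lemma \ref{lem:compare}. Dominated convergence in \eqref{eq:excursions}, together with \eqref{eq:harnack}, gives $C_\mu(x)=0$ for all $x$.

\emph{Case 2: $\EE b=1$ and $\Var b<\infty$.} The same argument gives $R^np_n(x)=O(n^{-3/2})$. By Proposition \ref{prop:skeleton} and \eqref{eq:tree}, we have the following formula, where $\sigma$ ranges over the skeletons representing $x$.
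\begin{align*}
R^np_n(x)=\sum_\sigma\mass(\sigma)\,\PP\left(|\sigma|+\tau W_{b(\sigma)}=n\right)
\end{align*}
After multiplication by $n^{3/2}$, the term indexed by $\sigma$ converges to $\tau^{3/2}\lambda\,b(\sigma)\mass(\sigma)$, where $\lambda>0$ is the constant in Proposition \ref{prop:gw}. By Fatou's lemma, $\sum b(\sigma)\mass(\sigma)<\infty$. The uniform bound in Proposition \ref{prop:gw} then lets us apply dominated convergence to the terms with $|\sigma|\leq n/2$.

The terms with $|\sigma|>n/2$ have an exponentially small sum. For those with $b(\sigma)\leq\eps|\sigma|$, this is Lemma \ref{lem:pattern}. The others have $b(\sigma)>\eps n/2$. Since $\EE W_1=\infty$, some truncation of $W_1$ has mean larger than $4/\eps$, and Hoeffding's inequality gives $\PP(W_{b(\sigma)}\leq n)\leq e^{-cn}$. We conclude that
\begin{align*}
C_\mu(x)=\tau^{3/2}\lambda\sum_\sigma b(\sigma)\mass(\sigma).
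\end{align*}
This is positive, since appending a bud to any skeleton representing $x$ produces one with a branch.
\end{proof}

\section{Entropy Gap for Polygons}

\subsection{Proof of Theorem \ref{thm:gap}}

Colours play no role in this section. We set $\pi_0=1$.

\begin{lemma}[Central polygon]\label{lem:central}
For all $n\geq1$, the following inequality holds.
\begin{align*}
p_n\leq n\sum_{l=0}^n\pi_l\sum_{\substack{n_1+\cdots+n_{l+3}=n-l\\0\leq n_i\leq n/2}}p_{n_1}\cdots p_{n_{l+3}}
\end{align*}
\end{lemma}

\begin{proof}
View a loop of length $n$ as a cyclic word. Partition it into single \emph{free letters} and \emph{blocks}, where a block is a non-empty subword of length at most $n/2$ that represents $e$. Choose a partition with the fewest free letters, and among those, one with the fewest blocks.

The free letters form a loop, whose length we call $l$. This loop is empty or a polygon. Otherwise it would split cyclically into two non-empty loops. The two arcs of the original word that they span are disjoint and represent $e$, so the shorter arc could be made a single block, reducing the number of free letters.

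Two adjacent blocks have total length more than $n/2$, or else we could merge them. There are therefore no two disjoint pairs of adjacent blocks. It follows that every gap between free letters contains at most one block, except for possibly one gap containing at most three. If $l=0$, there are at most three blocks in all. Rotating the word to start at the exceptional gap, and allowing empty blocks, gives the inequality. The factor $n$ accounts for the rotation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By Theorem \ref{thm:limit}, it is enough to derive a contradiction from $n^{3/2}R^np_n\to0$. By \eqref{eq:gap}, there are $Z>G(R)$, $\delta_0>0$ and $\theta<1$ such that
\begin{align*}
\pi_l\,(Re^{\delta_0}Z)^l\leq C\theta^l\qquad\text{for all }l.
\end{align*}
Let $A=1+2\sup_jj^{3/2}R^jp_j$. For $0<\delta\leq\delta_0$, set $t_j=(Re^\delta)^jp_j$. Suppose that for some $\eps\leq1$, $n_0$ and $n$, we know the following.
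\begin{align}\label{eq:hyp}
\sum_{j<n}t_j\leq Z,\qquad t_j\leq Aj^{-3/2}\ \ (1\leq j<n),\qquad t_j\leq\eps j^{-3/2}\ \ (n_0\leq j<n)
\end{align}
We estimate $t_n$ with Lemma \ref{lem:central}, assuming that $n$ is large in terms of $n_0$.

The terms with $l>n^{1/4}$ contribute at most $Cn\theta^{n^{1/4}}$. Suppose that $l\leq n^{1/4}$. Since every $n_i$ is at most $n/2$, the two largest of the $n_i$ are both at least $n/(4l+12)\geq n_0$. If the other $l+1$ indices are fixed and have sum $s$, there are at most $l+s+1$ choices for the values of these two, again because both are at most $n/2$. By \eqref{eq:hyp}, we have $\sum_{j<n}jt_j\leq2A\sqrt n$. The sum of the products $t_{n_1}\cdots t_{n_{l+3}}$ is therefore at most
\begin{align*}
(l+3)^2\cdot\eps^2\left(\frac{4l+12}{n}\right)^3\cdot(l+1)\left(Z^{l+1}+2A\sqrt n\,Z^l\right).
\end{align*}
Multiplying by $n\pi_l(Re^\delta)^l$ and summing over $l$, we get a constant $C_1\geq1$, independent of $\eps$, $n_0$ and $\delta$, such that
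\begin{align}\label{eq:step}
t_n\leq C_1\eps^2n^{-3/2}+C_1n\theta^{n^{1/4}}.
\end{align}

We now fix the parameters. Let $\eps=1/(2C_1)$. Pick $n_0$ such that $R^jp_j\leq\frac\eps2j^{-3/2}$ for $j\geq n_0$, and $\sum_{j\geq n_0}j^{-3/2}<Z-G(R)$. Pick $n_1>n_0$ such that for $n\geq n_1$, the derivation of \eqref{eq:step} is valid, and its right hand side is at most $\eps n^{-3/2}$. Finally, pick $\delta$ so small that $e^{\delta n_1}\leq2$ and $e^{\delta n_0}G(R)+\sum_{j\geq n_0}j^{-3/2}\leq Z$.

With these choices, the third condition in \eqref{eq:hyp} implies the other two. It holds for $n=n_1$, and by \eqref{eq:step} it then holds for all $n$. Hence $G(Re^\delta)\leq Z$, which contradicts the definition of $R$.
\end{proof}

\subsection{Walks Concentrated Near a Free Subgroup}

We use the following results of Dahmani, Guirardel and Osin \cite[Theorems 2.24 and 4.24]{DGO}. An acylindrically hyperbolic group $\Gamma$ has a maximal finite normal subgroup $E$. If $E$ is trivial, then $\Gamma$ contains a hyperbolically embedded free subgroup $F=\langle a_1,a_2\rangle$ of rank $2$. For such a subgroup, there is a possibly infinite set $X\subset\Gamma$ and a presentation
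\begin{align*}
\Gamma=(F(X)*F)/\langle\!\langle\mathcal R\rangle\!\rangle
\end{align*}
with two properties. First, the relators have bounded length in the alphabet $X^{\pm1}\sqcup F$, and involve only finitely many letters from $F$. Second, a word of length $n$ in this alphabet that is trivial in $\Gamma$ equals, in $F(X)*F$, a product of at most $Cn$ conjugates of relators and their inverses.

\begin{proof}[Proof of Theorem \ref{thm:open}]
The group $\Gamma/E$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup \cite[Lemma 5.10]{Hull}. The projected walk has return probabilities $\sum_{x\in E}p_n(x)$. By \eqref{eq:harnack}, it has the same $R$, and its limit vanishes if $C_\mu$ does. Since a free pair in $\Gamma/E$ lifts to a free pair in $\Gamma$, we may assume that $E$ is trivial.

Consider a polygon of length $l\geq3$ with steps in $S$, of which $j$ lie outside $\{a_1^{\pm1},a_2^{\pm1}\}$. We claim that $l\leq C_0j$, where $C_0$ depends on $S$ but not on $\mu$. Since $F$ is free, $j\geq1$. Replace each of these $j$ steps by a fixed word in $X\sqcup\{a_1,a_2\}$ and their inverses. The result has length at most $Cj$ in the alphabet $X^{\pm1}\sqcup F$, so it is a product of at most $Cj$ conjugates of relators and their inverses in the free group $F(X)*F$.

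We pass to the associated $1$-cycle in the Cayley graph of $\Gamma$ with respect to $X\sqcup\{a_1,a_2\}$. It is a signed sum of at most $Cj$ translates of relator cycles, so its $\ell^1$-norm is at most $Cj$. On the other hand, the $l-j$ steps that we did not replace traverse distinct edges, and at most $Cj$ of these edges can be cancelled by the replacement words. This proves the claim.

If $\mu$ is as in the statement and $\eps\leq1/8$, then a step lies outside $\{a_1^{\pm1},a_2^{\pm1}\}$ with probability at most $4\eps$. The claim gives $\pi_l\leq2^l(4\eps)^{l/C_0}$ for $l\geq3$. Lemma \ref{lem:green} gives $RG(R)\leq8\sqrt2$. Hence \eqref{eq:gap} holds once $\eps$ is small enough.
\end{proof}

\subsection{Right-Angled Artin Groups}

\begin{proof}[Proof of Theorem \ref{thm:raag}]
Let $N$ be the number of vertices of the defining graph, where adjacent vertices commute. Since $N>2k$, the graph is not a join, so $\Gamma$ is acylindrically hyperbolic \cite[Section 8]{Osin}.

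Every non-empty word representing $e$ has a subword $sws^{-1}$, where $s$ is a letter and all generators occurring in $w$ are adjacent to the generator of $s$ \cite{Ser}. Cancelling such pairs one at a time matches the letters of the word in inverse pairs, in such a way that crossing pairs carry adjacent generators. In particular, no $k+2$ pairs cross each other mutually.

Suppose now that the word is a polygon of length $2n$. Then the crossing graph of the matching is connected. Otherwise its components would form a non-crossing partition of the letters, one part of which is a proper subword, and that subword would represent $e$.

Matchings of $2n$ points with no $k+2$ mutually crossing pairs correspond to oscillating tableaux of length $2n$ with at most $k+1$ rows \cite{CDDSY}. Each step of such a tableau adds or removes a box in one row, so there are at most $(2k+2)^{2n}$ of them. Given a matching with connected crossing graph, there are at most $Nk^{n-1}$ choices of generators and $2^n$ choices of signs. This gives the following bound.
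\begin{align*}
\limsup_{l\to\infty}\pi_l^{1/l}\leq\frac{\sqrt{8k}\,(k+1)}{2N}
\end{align*}

The graph has $N'=10(k+1)^3$ pairwise non-adjacent vertices, and these generate a free group. Lemma \ref{lem:green} gives $RG(R)\leq2N\sqrt{N'}/(N'-1)$. Since $N'\geq80$, the square of the product of the two bounds is
\begin{align*}
\frac{8k(k+1)^2N'}{(N'-1)^2}<\frac45\left(\frac{80}{79}\right)^2<1.
\end{align*}
Thus \eqref{eq:gap} holds, and Theorem \ref{thm:gap} applies with $\tau=2$.
\end{proof}

\appendix

\section{Total Weight of a Galton--Watson Tree}

In this appendix, we prove the estimate on branching processes used for Theorem \ref{thm:limit}. Let $(m,b)$ be a random vector in $\ZZ_{\geq0}^2$. Each individual of the process carries an independent copy of $(m,b)$, has $b$ children, and has weight $m$. Let $W_j$ be the total weight of $j$ independent trees. For constant weights, the first part of the proposition is classical (see \cite{Jan}).

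\begin{proposition}\label{prop:gw}
Suppose that $\EE b\leq1$, that the support of $(m,b)$ contains $0$ and generates $\ZZ^2$, and that $\PP(m=i,\ b\leq\eps i)\leq Ce^{-ci}$ for some $\eps>0$ and all $i$.
\begin{enumerate}[(i)]
\item If $\EE b=1$ and $\Var b<\infty$, then $n^{3/2}\PP(W_j=n)\leq Cj$ for all $j,n\geq1$, and
\begin{align*}
\lim_{n\to\infty}n^{3/2}\PP(W_j=n)=j\lambda,\qquad\text{where }\lambda=\sqrt{\frac{\EE m}{2\pi\Var b}}.
\end{align*}
\item Otherwise, $n^{3/2}\PP(W_1=n)\to0$.
\end{enumerate}
\end{proposition}

We use the following local central limit theorem \cite[Theorem 22.1]{BR}. Let $S_k$ be a random walk on $\ZZ^2$ whose step $X$ has finite second moment, and suppose that the differences of points in the support of $X$ generate $\ZZ^2$. Let $\gamma$ be the centered Gaussian density with the covariance of $X$. Then uniformly in $z\in\ZZ^2$, as $k\to\infty$,
\begin{align}\label{eq:lclt}
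\PP(S_k=z)=\frac1k\,\gamma\left(\frac{z-k\EE X}{\sqrt k}\right)+\frac{o(1)}{k+|z-k\EE X|^2}.
\end{align}

\begin{proof}[Proof of Proposition \ref{prop:gw}]
Let $S_k$ be the walk with step $X=(m,b-1)$. The cycle lemma, applied to the depth-first exploration of the forest, gives the Otter--Dwass formula.
\begin{align}\label{eq:otter}
\PP(W_j=n)=\sum_{k\geq1}\frac jk\,\PP\big(S_k=(n,-j)\big)
\end{align}
We have $m\leq b/\eps+\zeta$, where $\zeta=m\mathbf 1_{\{b\leq\eps m\}}$ has an exponential moment. Hence $\bar m=\EE m$ is finite, and $X$ has a finite second moment if $b$ does.

On the event $S_k=(n,-j)$, the values of $b$ add up to less than $k$. If $k\leq\eps n/2$, the values of $\zeta$ must then add up to at least $n/2$. By Chernoff's bound, there is an $\eta>0$ such that the terms of \eqref{eq:otter} with $k<k_0=\lceil\eta n\rceil$ contribute at most $Cje^{-cn}$. We only need to consider $k\geq k_0$.

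\emph{Proof of (i).} By \eqref{eq:lclt}, we have $\PP(S_k=(n,-j))\leq C/(k+|n-k\bar m|^2)$. The sum of these bounds over $k\geq k_0$ is $O(n^{-1/2})$, which gives the uniform estimate. For fixed $j$, the same computation shows that the error terms in \eqref{eq:lclt} contribute $o(n^{-3/2})$ to \eqref{eq:otter}. The main terms form a Riemann sum concentrated at $k=n/\bar m+O(\sqrt n)$, which is asymptotic to
\begin{align*}
j\left(\frac n{\bar m}\right)^{-3/2}\frac1{\bar m}\int\gamma(s,0)\,ds=j\lambda n^{-3/2}.
\end{align*}

\emph{Proof of (ii).} Let $z=(n,-1)$. We have to show that $\sum_{k\geq k_0}\PP(S_k=z)=o(n^{-1/2})$. The first coordinate of the walk is non-decreasing, so the time spent on any vertical line is dominated by a geometric random variable.

Call a step \emph{small} if $|X|\leq B$. Take $B$ so large that a step is small with probability more than $1/2$, and that \eqref{eq:lclt} applies to the law of a step conditioned to be small. Let $\gamma_B$ be the corresponding Gaussian density, and let $\sigma_B^2$ be the variance of its second coordinate. Set $l=\lfloor k_0/2\rfloor$. Outside an event of exponentially small probability, at least $l$ of the first $k_0$ steps are small. We may discard that event, by the Markov property at time $k_0$.

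Let $A$ be the sum of the first $l$ small steps, and set $S_k'=S_k-A+\EE A$ for $k\geq k_0$. Condition on which steps are small, and on the values of all steps other than these $l$. Applying \eqref{eq:lclt} to $A$ bounds the sum we want, up to an exponentially small term, by
\begin{align*}
\EE\sum_{k\geq k_0}\left(\frac1l\,\gamma_B\left(\frac{z-S'_k}{\sqrt l}\right)+\frac{o(1)}{l+|z-S_k'|^2}\right).
\end{align*}
After time $k_0$, the process $S'$ is a random walk with step $X$. Summing over vertical lines shows that the error terms contribute $o(l^{-1/2})$. In the same way, the times at which $S'$ is outside the vertical strip of half-width $t\sqrt l$ around $z$ contribute at most $\delta(t)l^{-1/2}$, where $\delta(t)\to0$ as $t\to\infty$ for fixed $B$. It remains to estimate the expectation of
\begin{align*}
Z_n=\frac1{\sqrt l}\sum_{\substack{k\geq k_0\\S'_k\text{ in the strip}}}\gamma_B\left(\frac{z-S'_k}{\sqrt l}\right).
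\end{align*}
The strip contains $O(\sqrt l)$ vertical lines of the lattice, so the variables $Z_n$ are bounded in $L^2$. It is therefore enough to bound them in probability.

If $\EE b<1$, the law of large numbers shows that with probability tending to $1$, the second coordinate of $S_k'$ is below $-cn$ for all $k\geq k_0$. Hence $\EE Z_n\to0$.

If $\EE b=1$, we apply the law of large numbers from the first time $k\geq k_0$ at which $S'$ is in the strip. With probability tending to $1$, the walk crosses the strip within distance $o(\sqrt l)$ of a horizontal line traversed at speed $\bar m$. Comparing $Z_n$ with a Riemann sum gives
\begin{align*}
\limsup_{n\to\infty}\EE Z_n\leq\frac1{\bar m}\sup_y\int\gamma_B(s,y)\,ds=\frac1{\bar m\sqrt{2\pi}\,\sigma_B}.
\end{align*}
In this case $\Var b=\infty$, so $\sigma_B\to\infty$ as $B\to\infty$. Letting $t\to\infty$ and then $B\to\infty$ completes the proof.
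\end{proof}

\end{document}
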